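\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\NOV}{\mathcal{N}_{\mathrm{OV}}}
\newcommand{\dens}{\mathfrak{n}}
\newcommand{\wb}{\overline{w}}
\newcommand{\wl}{\underline{w}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\title[Fermi stars for the Einstein--Dirac equations]{Fermi stars for the
Einstein--Dirac equations up to the Oppenheimer--Volkoff limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

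\begin{document}

\begin{abstract}
We study the static, spherically symmetric Einstein--Dirac equations for $N$
fermions filling the lowest positive energy levels of their own gravitational
field. When the fermion mass is small compared with the Planck mass, we obtain
solutions for every $N$ up to any fixed fraction of the Oppenheimer--Volkoff
limit. We also show that every Oppenheimer--Volkoff star is a limit of such
solutions. The main tool is a concavity estimate, uniform in $N$, which lets us
maximize the action with respect to the radial coefficient of the metric.
\end{abstract}

\maketitle

\section{Introduction and main results}

In a static, spherically symmetric space-time with metric
\[
 -e^{2u(r)}dt^2+a(r)^2dr^2+r^2d\sigma_{S^2}
\]
the Dirac Hamiltonian is a direct sum of the radial operators
\[
 H_\kappa=e^{u}\Bigl(\frac1a\,J\frac{d}{dr}+B_\kappa\Bigr),\qquad
 J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
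 B_\kappa=\begin{pmatrix}1&\kappa/r\\ \kappa/r&-1\end{pmatrix}.
\]
Here $\kappa\in\Z\setminus\{0\}$, and $H_\kappa$ occurs $2\abs\kappa$ times. The
speed of light, Planck's constant $\hbar$ and the fermion mass $m$ are set equal
to one, so that Newton's constant is $G=(m/m_{\mathrm{Planck}})^2$. For
$i=(\kappa,j)$ with $j\ge1$, let $\lambda_i$ be the $j$-th eigenvalue of
$H_\kappa$ in $(0,1)$, and put $\lambda_i=1$ if there is none.

A \emph{configuration} is a finitely supported family of occupation numbers
$\nu_i\in[0,1]$, non-increasing in $j$. The shell $i$ then contains
$n_i=2\abs\kappa\nu_i$ fermions, and $N=\sum n_i$ is the number of particles.
The bound $\nu_i\le1$ is the exclusion principle. Adding the energy-momentum
tensors of the shells, computed in \cite{FSY1,FSY2}, we get the Einstein--Dirac
equations
\begin{equation}\label{ED}\tag{ED}
\begin{cases}
 H_\kappa\Phi_i=\lambda_i\Phi_i,\qquad
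 \int_0^\infty\abs{\Phi_i}^2ae^{-u}\,dr=1\qquad\text{if }\nu_i>0,\\[3pt]
 \bigl(r(1-a^{-2})\bigr)'=\cE:=2Ge^{-2u}\sum_i n_i\lambda_i\abs{\Phi_i}^2,\\[3pt]
 a^{-2}(1+2ru')-1=\cP:=2Ge^{-u}\sum_i n_i\,
 \Phi_i\cdot(\lambda_ie^{-u}-B_\kappa)\Phi_i ,
\end{cases}
\end{equation}
where $\Phi_i\colon(0,\infty)\to\R^2$. The remaining Einstein equation follows
from these by the Bianchi identity.

By a \emph{solution} we mean one which is smooth on $(0,\infty)$ and such that
\begin{gather*}
 \Phi_i=O(r),\quad a-1=O(r^2),\quad u'=O(r)\qquad\text{as }r\to0,\\
 u\to0,\quad r(1-a^{-2})\to2GM\qquad\text{as }r\to\infty.
\end{gather*}
The number $M$ is the ADM mass. A configuration is \emph{filled up to}
$\mu\in(0,1)$ if $\nu_i=1$ when $\lambda_i<\mu$ and $\nu_i=0$ when
$\lambda_i>\mu$. A solution with such a configuration is called a \emph{Fermi
star}. Our first result is the following.

\begin{thm}\label{thm:minmax}
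Let $G>0$, $N\ge1$ and $v=GN^{2/3}$.
\begin{itemize}
\item[(i)] There are absolute constants $c_0,C>0$ such that, if $v\le c_0$,
there is a Fermi star with $N$ particles, and $C^{-1}v^2\le 1-M/N\le Cv^2$.
\item[(ii)] For every $K\ge1$ there is $v_K>0$ with the following property. If
$v\le v_K$, then \eqref{ED} has a solution for every configuration of $N$
particles supported in $\{\abs\kappa,j\le KN^{1/3}\}$.
\end{itemize}
\end{thm}

In a Fermi star the shells at the level $\mu$ may be partly occupied. Part (ii),
with $K=2$, gives solutions made of closed shells only, that is Slater
determinants, for every even $N\le (v_2/G)^{3/2}$. Indeed, every integer between
$0$ and $l^2(l+1)/2$ has the form $\sum_{\kappa=1}^l\kappa j_\kappa$ with
$0\le j_\kappa\le l$, and one can take $l=\lceil N^{1/3}\rceil$.

The classical model of a neutron star \cite{OV} replaces the spinors with a
degenerate Fermi gas. Its number density, pressure and energy density are
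\[
 \dens(\Omega)=\frac{(\Omega^2-1)_+^{3/2}}{3\pi^2},\qquad
 P(\Omega)=\int_0^\Omega\dens,\qquad \rho(\Omega)=\Omega\,\dens(\Omega)-P(\Omega).
\]
In the variable $x=\sqrt G\,r$ the equations of the model are
\begin{equation}\label{OV}\tag{OV}
 \bigl(x(1-a^{-2})\bigr)'=8\pi x^2\rho(\mu e^{-u}),\qquad
 a^{-2}(1+2xu')-1=8\pi x^2P(\mu e^{-u}).
\end{equation}
For each central value $\omega=\mu e^{-u(0)}>1$ there is exactly one solution
$(u,a,\mu)$ on $[0,\infty)$ with $a(0)=1$ and $u(\infty)=0$. It has $u$
increasing and $\mu<1$, so the gas fills a bounded region; see \cite{RR}. We call
it an \emph{OV star} and set
\[
 \cN(\omega)=\int_0^\infty4\pi x^2\,\dens(\mu e^{-u})\,a\,dx,\qquad
 \NOV=\sup_{\omega>1}\cN(\omega).
\]
The Oppenheimer--Volkoff limit for the number of particles is $\NOV G^{-3/2}$.
Below, convergence to an OV star means that $\mu$ converges, that $u$ and $a$
converge uniformly as functions of $x$, and that $G^{3/2}N\to\cN(\omega)$.

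\begin{thm}\label{thm:OV}
\begin{itemize}
\item[(i)] For every $\cN_0<\NOV$ there is $G_0>0$ such that a Fermi star with
$N$ particles exists whenever $G\le G_0$ and $1\le N\le\cN_0G^{-3/2}$.
\item[(ii)] Every OV star is the limit, as $G\to0$, of Fermi stars.
\item[(iii)] Consider a sequence of Fermi stars with $G\to0$ such that, for
some constant $A$,
\[
 \abs u\le A\min(1,\tfrac1x),\quad \abs{a-1}\le A\min(x,\tfrac1x),\quad
 \mu\le1-\tfrac1A,\quad G^{3/2}N\ge\tfrac1A .
\]
Then a subsequence converges to an OV star. In particular
$\limsup G^{3/2}N\le\NOV$.
\end{itemize}
\end{thm}

The self-consistent equations for $N$ gravitating Dirac particles go back to
Ruffini and Bonazzola \cite{RB}, who recovered \eqref{OV} from them by a formal
semiclassical argument. Solutions were found numerically by Finster, Smoller and
Yau \cite{FSY1} for two fermions, and in \cite{LHHD} for a single shell of high
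angular momentum; see \cite{ELS} for a discussion of the existence problem. The
existence proofs known to us are those of Rota Nodari \cite{RN} and Stuart
\cite{St}. They treat two fermions in the lowest shell, by perturbation of the
Newtonian limit. Theorem \ref{thm:OV} covers the whole range of particle numbers
of the classical model, and part (ii) includes strong fields with arbitrarily
large central redshift.

For Newtonian gravity and kinetic energy $\sqrt{1-\Delta}$, the Chandrasekhar
limit was established by Lieb and Yau \cite{LY}, and Hartree--Fock stars were
studied in \cite{LL}. Unlike \cite{LY}, we start from mean-field equations. We
do not include the Dirac sea among the sources, we do not discuss stability, and
our constants $c_0$, $G_0$ are not explicit.

The proof of Theorem \ref{thm:minmax} adapts the method which Coti Zelati and
Nolasco \cite{CZN} used for one electron coupled to its own electromagnetic
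field. They maximize a strongly indefinite functional over its negative
directions and prove uniqueness of the maximizer by an estimate on the second
derivative. They then minimize the reduced functional, and keep the multiplier
below the continuum with widely spread test functions in the Coulomb tail. It was
observed in \cite{Sere} that this construction is not easy to extend to many
particles.

In our problem the negative directions are the lower components of the spinors,
as in \cite{DES}, and the coefficient $a$. The positive directions are the upper
components, the function $u$ and the occupation numbers. The exclusion principle
makes the functional strictly concave in $a$, uniformly in $N$. For Theorem
\ref{thm:OV} we use the same second derivative estimate to differentiate Weyl's
law with respect to the metric, as is done by concavity in Thomas--Fermi theory
\cite{LS}, and we conclude with a fixed point argument.

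\section{The radial Dirac operator and its min-max levels}

Let $A\ge1$, $0<p\le1$, $r_0>0$ and $\varpi(t)=\min(t,1/t)$. We say that a pair
$(u,a)$, with $u$ continuous and $a$ measurable, is
$(A,p,r_0)$-\emph{admissible} if
\begin{equation}\label{adm}
 \abs u\le Ap^2\min(1,r_0/r),\qquad \abs{a-1}\le Ap^2\varpi(r/r_0),\qquad
 a\ge1-\frac1{16A}.
\end{equation}
In this section and in the next one the metric is admissible, and the constants
$C,c>0$ depend on $A$ only. We write $\norm{\cdot}$ for the norm of
$L^2(0,\infty)$, and $H^1_0=H^1_0(0,\infty)$. We set
\[
 T=J\frac d{dr}+aB_\kappa,\qquad W=ae^{-u},\qquad
 D=\frac1a\frac d{dr}-\frac\kappa r,\qquad D^*=-\frac1a\frac d{dr}-\frac\kappa r .
\]
Then $H_\kappa=W^{-1}T$ acts in $L^2(W\,dr)$, whose scalar product is denoted by
$\langle\cdot,\cdot\rangle$. For $\Phi=(f,g)$ and $\Omega=\lambda e^{-u}$, the
equation $H_\kappa\Phi=\lambda\Phi$ reads
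\begin{equation}\label{system}
 Df=-(1+\Omega)g,\qquad D^*g=(1-\Omega)f .
\end{equation}

An integration by parts gives, for $y\in H^1_0$,
\[
 \int\Bigl(\frac{y'}a\mp\frac{\kappa y}r\Bigr)^2a\,dr
 =\int\Bigl(\frac{y'^2}a+(\kappa^2a\mp\kappa)\frac{y^2}{r^2}\Bigr)dr .
\]
We have $1/a\ge1/(2A)$. Moreover $\kappa^2a-\abs\kappa$ is at least $\kappa^2/4$
if $\abs\kappa\ge2$, and at least $-1/(16A)$ if $\abs\kappa=1$. Hardy's
inequality $\norm{y/r}\le2\norm{y'}$ therefore yields
\begin{equation}\label{hardy}
 \norm{y'}+\abs\kappa\norm{y/r}\le C\min(\norm{Dy},\norm{D^*y}).
\end{equation}

For $a=1$ the operator $T$ is the free radial Dirac operator, which is
self-adjoint on $H^1_0\times H^1_0$ with spectrum $\{\abs\lambda\ge1\}$; see
\cite{Th}. By \eqref{adm}, $T-\lambda W$ differs from the free operator minus
$\lambda$ by a bounded matrix which is $O(1/r)$ at infinity. Hence $H_\kappa$ is
self-adjoint on the same domain, and its spectrum in $(-1,1)$ is discrete. The
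eigenvalues are simple, since the Wronskian of two solutions is constant. The
square of $a^{-1}T$ is $1+\operatorname{diag}(D^*D,DD^*)\ge1$ in $L^2(a\,dr)$.
Consequently
\begin{equation}\label{gap}
 \abs{H_\kappa}\ge e^{-Ap^2},\qquad\text{and so}\qquad 0\le1-\lambda_i\le Ap^2 .
\end{equation}

\begin{rem}\label{rem:cont}
Suppose that a sequence of $(A,p,r_0)$-admissible metrics converges in measure.
By dominated convergence the zero order coefficients of $T-\lambda W$ converge
in $L^2$. Thus $T-\lambda W$ converges in norm as an operator from $H^1_0$ to
$L^2$. It follows that every $\lambda_i$ converges. If the limit is less than
$1$, then $\Phi_i$ converges in $H^1_0$, up to sign.
\end{rem}

For $0\le\lambda<1$ and $\Phi=(f,g)$, the form
$\langle\Phi,(H_\kappa-\lambda)\Phi\rangle$ is strictly concave in $g$. Its
supremum over $g$ is
\begin{equation}\label{q}
 q_\lambda(f)=\int\Bigl(\frac{\abs{Df}^2}{1+\Omega}+(1-\Omega)f^2\Bigr)a\,dr .
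\end{equation}
The form $q_\lambda$ is coercive on $H^1_0$ up to a compact term. It is strictly
decreasing in $\lambda$, and $q_0>0$. By \eqref{system}, its kernel corresponds
to that of $H_\kappa-\lambda$. Hence \emph{the Morse index of $q_\lambda$ is the
number of eigenvalues of $H_\kappa$ in $(0,\lambda)$}. This is the min-max
principle of \cite{DES} in the present setting.

\begin{lem}\label{lem:levels}
Let $i=(\kappa,j)$.
\begin{itemize}
\item[(i)] $1-\lambda_i\le C(p^2r_0)^2/\max(\abs\kappa,j)^2$.
\item[(ii)] If $u\le-\tau$ on $[\ell,2\ell]$, with $0<\tau\le\frac12$ and
$C(\kappa^2+j^2)\le\tau\ell^2$, then $\lambda_i\le1-\tau/2$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{adm} and \eqref{hardy},
\[
 C\,q_\lambda(f)\ge\int\Bigl(f'^2+\Bigl(\frac{\kappa^2}{r^2}+1-\lambda
 -\frac{C'p^2r_0}{r}\Bigr)f^2\Bigr)dr .
\]
If $\lambda=\lambda_i<1$, the left side is non-positive on a space of dimension
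$j$. The $j$-th Dirichlet eigenvalue of $-d^2/dr^2-Z/r$ is $-Z^2/(4j^2)$, and
$\kappa^2/r^2-Z/r\ge-Z^2/(4\kappa^2)$. This gives (i).

For (ii) take $\lambda=1-\tau/2$, so that $1-\Omega\le-\tau/4$ on
$[\ell,2\ell]$. On the span of the first $j$ Dirichlet eigenfunctions of this
interval we have
$q_\lambda(f)\le(C'(\kappa^2+j^2)\ell^{-2}-\tau/4)\int f^2a$, which is negative.
\end{proof}

\section{Notation and preliminary results}

Eigenfunctions are always normalized in $L^2(W\,dr)$. Since $\kappa$ is fixed in
this section, we denote by $\Phi_j$ those with eigenvalues $\lambda_j\in(0,1)$.
The first estimate of the next lemma is where the exclusion principle enters.

\begin{lem}\label{lem:pointwise}
\begin{itemize}
\item[(i)] For almost every $r$,
\[
 \sum_j\abs{\Phi_j(r)}^2\le Cp\min\Bigl(1,\frac{pr}{\abs\kappa}\Bigr)^2,\qquad
 \sum_j\abs{\Phi_j'(r)}^2\le Cp^3 .
\]
Moreover $\norm{\Phi_j'}+\abs\kappa\norm{\Phi_j/r}\le Cp$.
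\item[(ii)] $1-\lambda_j\le C\langle\Phi_j,\abs u\Phi_j\rangle$.
\item[(iii)] If $\lambda_j\le1-\eps$ and $r\ge8Ap^2r_0/\eps$, then
$\abs{\Phi_j(r)}^2\le Cp^2\eps^{-1/2}e^{-\sqrt\eps\,r/4}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\Phi=(f,g)=\sum c_j\Phi_j$ be a finite sum with $\sum c_j^2=1$. Put
$(\tilde f,\tilde g)=\sum c_j(\lambda_j-1)\Phi_j$. By \eqref{gap} this is a
combination of the same kind, multiplied by a number of size at most $Ap^2$. From
\eqref{system},
\begin{equation}\label{span}
 D^*g=(1-e^{-u})f-e^{-u}\tilde f,\qquad Df+2g=(1-e^{-u})g-e^{-u}\tilde g .
\end{equation}
Both right sides have norm at most $Cp^2$. Therefore
\[
 \int\abs{Df}^2a=\int Df\,(Df+2g)\,a-2\int f\,D^*g\,a\le Cp^2(\norm{Df}+1),
\]
so that $\norm{Df}+\norm g\le Cp$. By \eqref{hardy},
\[
 \norm{f'}+\abs\kappa\norm{f/r}\le Cp,\qquad
 \norm{g'}+\abs\kappa\norm{g/r}\le Cp^2 .
\]
Since $y(r)^2\le2\norm{y'}\min(\norm y,r\norm{y/r})$ for $y\in H^1_0$, we obtain
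\[
 f(r)^2\le Cp\min(1,pr),\qquad g(r)^2\le Cp^3\min(1,pr).
\]
The same bounds hold for $p^{-2}(\tilde f,\tilde g)$. Let $z$ be either $Df$ or
$-D^*g$. By \eqref{span}, $\abs z\le Cp^{3/2}\min(1,pr)^{1/2}$ and
$\norm z\le Cp$. Hence
\[
 \sup\abs z+\int_0^\infty\abs{z(t)}\frac{dt}t\le Cp^{3/2}.
\]

The corresponding component $y$ of $\Phi$ solves $y'/a-ky/r=z$, with
$k=\pm\kappa$. Thus $(y\gamma^{-k})'=az\gamma^{-k}$, where
$\gamma(r)=\exp\int_1^ra(t)\,dt/t$. For $r\le t$ we have
$\gamma(r)/\gamma(t)\le(r/t)^{3/4}$. We also have
$\gamma(r)/\gamma(t)\le Cr/t$, because $\int\abs{a-1}\,dt/t\le2A$. We integrate
the equation over $(0,r)$ if $k<0$ and over $(r,\infty)$ if $k>0$. This gives
\[
 \abs{y(r)}\le\frac{Cr}{\abs k}\sup\abs z\quad(k\ne1),\qquad
 \abs{y(r)}\le Cr\int_0^\infty\abs z\frac{dt}t\quad(k=1).
\]
So $\abs\kappa\abs{\Phi(r)}/r+\abs{\Phi'(r)}\le Cp^{3/2}$, and we already know
that $\abs{\Phi(r)}^2\le Cp$. To get (i), fix $r$ and choose $(c_j)$
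proportional to the values at $r$ of one component of $(\Phi_j)$ or of
$(\Phi_j')$.

(ii) For a single eigenfunction $(f,g)$, \eqref{system} gives
\begin{equation}\label{fg}
 a^{-1}(fg)'=(\Omega-1)f^2-(\Omega+1)g^2 .
\end{equation}
Hence $\int(\Omega-1)f^2a=\int(\Omega+1)g^2a\ge0$. It follows that
$\int f^2a\ge c$ and that $(1-\lambda_j)\int f^2a\le C\int\abs uf^2a$.

(iii) For $r\ge r_1=4Ap^2r_0/\eps$ we have $\abs u\le\eps/4$, so
$\Omega\le1-\eps/2$. Then \eqref{fg} gives
$(fg)'\le-a(g^2+\eps f^2/2)\le-\sqrt\eps\,\abs{fg}$. As $fg$ vanishes at
infinity, $0\le fg\le Cp^2e^{-\sqrt\eps(r-r_1)}$ and
$\int_r^\infty\abs{\Phi_j}^2\le C(fg)(r)/\eps$. We conclude with
$\abs{\Phi_j(r)}^2\le2\norm{\Phi_j'}\norm{\Phi_j}_{L^2(r,\infty)}$.
\end{proof}

We now let the metric move along a path of admissible metrics for which $T$ and
$W$ depend smoothly on a parameter $t$. Simple eigenvalues and their
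eigenfunctions are then smooth in $t$, by the implicit function theorem, and
$\dot\lambda_j=\int\Phi_j\cdot(\dot T-\lambda_j\dot W)\Phi_j$. For a
configuration whose occupied levels are less than $1$, this gives
\begin{equation}\label{first}
 \frac d{dt}\sum_in_i\lambda_i
 =\frac1{2G}\int e^u\bigl(\dot u\,a\,\cE-\dot a\,\cP\bigr)dr .
\end{equation}
We shall also use the identity
\begin{equation}\label{press}
 \Phi_j\cdot(\lambda_je^{-u}-B_\kappa)\Phi_j=a^{-1}\Phi_j\cdot J\Phi_j' .
\end{equation}

\begin{lem}\label{lem:second}
Let $1\ge\nu_1\ge\nu_2\ge\dots\ge0$ be finitely supported, with $\lambda_j<1$
whenever $\nu_j>0$. Suppose that either $a$ or $e^{-u}$ is an affine function of
$t$, with derivative $\phi$, while the other one is fixed. Then
\[
 \frac{d^2}{dt^2}\sum_j\nu_j\lambda_j\le
 C\int\phi^2\sum_j\nu_j\bigl(\abs{\Phi_j}^2+\abs{\Phi_j'}^2\bigr)dr .
\]
\end{lem}

\begin{proof}
After a summation by parts it is enough to consider $\sum_{j\le l}\lambda_j$. In
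both cases $T$ and $W$ are affine in $t$. Put $\zeta=\dot W/W$ and
$F_j=W^{-1}(\dot T-\lambda_j\dot W)\Phi_j$. Then $\abs\zeta\le C\abs\phi$ and,
by the eigenvalue equation,
$\abs{F_j}\le C\abs\phi(\abs{\Phi_j}+\abs{\Phi_j'})$. Differentiating the
equation and the normalization we find
\[
 (H_\kappa-\lambda_j)\dot\Phi_j=\dot\lambda_j\Phi_j-F_j,\qquad
 2\langle\dot\Phi_j,\Phi_j\rangle=-\langle\zeta\Phi_j,\Phi_j\rangle .
\]
Let $F_{kj}=\langle\Phi_k,F_j\rangle$ and
$\zeta_{kj}=\langle\Phi_k,\zeta\Phi_j\rangle$. Since $\dot\lambda_j=F_{jj}$,
\[
 \ddot\lambda_j=2\langle\dot\Phi_j,F_j\rangle-F_{jj}\zeta_{jj}
 =-2\langle F_j,(H_\kappa-\lambda_j)_\perp^{-1}F_j\rangle-2F_{jj}\zeta_{jj},
\]
where the inverse is taken on the orthogonal complement of $\Phi_j$.

The spectrum above $\lambda_l$ gives a non-positive contribution. By
\eqref{gap}, the negative spectrum contributes at most $C\norm{F_j}^2$. In the
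remaining terms the small denominators cancel, because
$F_{kj}-F_{jk}=(\lambda_k-\lambda_j)\zeta_{kj}$. Indeed,
\[
 -2\sum_{\substack{j,k\le l\\ k\ne j}}\frac{F_{kj}^2}{\lambda_k-\lambda_j}
 -2\sum_{j\le l}F_{jj}\zeta_{jj}=-2\sum_{j,k\le l}F_{kj}\zeta_{kj}.
\]
By Bessel's inequality this is at most
$C\sum_{j\le l}(\norm{F_j}^2+\norm{\zeta\Phi_j}^2)$.
\end{proof}

\begin{rem}\label{rem:reg}
Suppose that an admissible metric, with $u$ and $a$ locally absolutely
continuous on $(0,\infty)$, satisfies \eqref{ED} almost everywhere. Then it is a
solution in the sense of the Introduction. Smoothness on $(0,\infty)$ follows by
bootstrap. At the origin $\Phi_i=O(r)$ by Lemma \ref{lem:pointwise}, and
$fg=O(r^3)$ by \eqref{fg}. Hence $\cE$ and $\cP$ are $O(r^2)$, and so are $a-1$
and $ru'$. At infinity $\cE$ decays exponentially, so $M$ is finite. Note also
that $a\ge1$, since $\cE\ge0$.
\end{rem}

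\section{Maximization problem}

Fix $N\ge1$ and $G>0$. For a constant $\eta\in(0,1]$ to be chosen, we set
\[
 v=GN^{2/3},\quad R=\frac{N^{1/3}}v,\quad r_0=\eta R,\quad
 p^2=\frac{GN}{r_0}=\frac{v^2}\eta,\quad \wb(r)=4p^2\varpi(r/r_0).
\]
We use $w=ru'$ as unknown. For $\abs w\le\wb$ let
\[
 u(r)=-\int_r^\infty w(t)\frac{dt}t,\qquad
 \mathcal A=\{a:\ \abs{a-1}\le2\wb\}.
\]
If $p$ is small and $a\in\mathcal A$, then $(u,a)$ is $(8,p,r_0)$-admissible.
Thus the constants of the previous sections are absolute. In particular
\begin{equation}\label{ubound}
 \abs u\le8\min(p^2,GN/r).
\end{equation}

Consider a configuration of $N$ particles whose occupied levels are less than
$1$. Let $Q(r)=\sum n_i\int_0^r\abs{\Phi_i}^2W$ be the number of particles
within radius $r$. By Lemma \ref{lem:pointwise}(i), each $\kappa$ contributes at
most $Cp^2r^2$ to $Q(r)$, and each particle contributes at most
$Cp^2r^2/\kappa^2$. We use the first bound for $\abs\kappa\le N^{1/3}$ and the
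second one for the other shells. This gives
$Q(r)\le C_0p^2r^2N^{1/3}=C_0\eta N(r/r_0)^2$, with an absolute constant
$C_0\ge1$. We fix $\eta=1/C_0$. Since also $Q\le N$, we get
\begin{equation}\label{Q}
 G\,Q(r)\le\tfrac14\,r\wb(r).
\end{equation}

Let $I_K=\{(\kappa,j):\abs\kappa,j\le KN^{1/3}\}$. By Lemma
\ref{lem:levels}(ii) there is an absolute constant $C_1\ge1$ such that, for
$0<\vartheta\le1$ and $\ell\ge C_1K^2R/\vartheta$,
\begin{equation}\label{tail}
 u(r)\le-\frac{\vartheta GN}r\ \text{ for }r\ge\ell\quad\Longrightarrow\quad
 \lambda_i\le1-\frac{\vartheta GN}{4\ell}\ \text{ for }i\in I_K .
\end{equation}

Let $1\le K_0\le K$. Let $\mathcal V$ be a compact convex set of configurations
of $N$ particles, all supported in $I_K$, which contains some $\nu^0$ supported
in $I_{K_0}$. With $C_2\ge1$ the constant in Lemma \ref{lem:pointwise}(ii), put
\[
 \ell_0=8C_1K_0^2R,\qquad L=2^{11}C_2\ell_0,\qquad \theta=\frac{r_0}{2L}.
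\]
Observe that $\ell_0/R$, $L/R$ and $\theta$ depend on $K_0$ only. We define
\[
 \mathcal W=\{w:\ \wl\le w\le\wb\},\qquad
 \wl(r)=\begin{cases}-\wb(r),&r<L,\\ \theta GN/r,&r\ge L.\end{cases}
\]
If $w\in\mathcal W$, then $u\le-\theta GN/r$ for $r\ge L$. By \eqref{tail}, for
all $w\in\mathcal W$ and $a\in\mathcal A$,
\begin{equation}\label{bound}
 \lambda_i\le1-c_Kv^2\ \text{ on }I_K,\qquad
 \lambda_i\le1-c_*v^2\ \text{ on }I_{K_0},
\end{equation}
where $c_*>0$ depends on $K_0$ only. From now on $v$ is small in terms of $K$.
The constants $c_K$, $C_K$ and those in $O(\cdot)$ may depend on $K$.

\begin{lem}\label{lem:P}
For $w\in\mathcal W$, $\nu\in\mathcal V$ and $a\in\mathcal A$ we have
$\abs\cP\le C_Kv\wb$.
\end{lem}

\begin{proof}
By \eqref{press}, Lemma \ref{lem:pointwise}(i) and the Cauchy--Schwarz
inequality,
\[
 \abs\cP\le CG\sum_{\abs\kappa\le KN^{1/3}}\abs\kappa\,p^2
 \min\Bigl(1,\frac{pr}{\abs\kappa}\Bigr)\le C_Kv^3\min(1,r/R).
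\]
This proves the claim for $r\le C_K'R$, whatever the constant $C'_K$. If $C'_K$
is large and $r\ge C_K'R$, then Lemma \ref{lem:pointwise}(iii) and
\eqref{bound} give $\abs{\Phi_i}\abs{\Phi_i'}\le C_Kv^2e^{-c_Kvr}\le C_Kv/r$.
Hence $\abs\cP\le C_Kv\,GN/r$ there.
\end{proof}

On $\mathcal W\times\mathcal V\times\mathcal A$ we consider the functional
\begin{gather*}
 \cI(w,\nu,a)=\sum_in_i\lambda_i+\frac1G\int_0^\infty e^u\,\Gamma\,dr,\\
 \Gamma=\frac{w^2-(a-1-w)^2}{2a}=w+1-\frac a2-\frac{1+2w}{2a}.
\end{gather*}
The integral is the gravitational action, up to sign and a boundary term.

\begin{prop}\label{prop:max}
For each $z=(w,\nu)\in\mathcal W\times\mathcal V$, the functional
$\cI(z,\cdot)$ has a unique maximizer $a_z$ in $\mathcal A$, and
\begin{equation}\label{strong}
 \cI(z,a)\le\cI(z,a_z)-\frac1{16G}\norm{a-a_z}^2\qquad\text{for all }a\in\mathcal A .
\end{equation}
The maximizer satisfies the last equation of \eqref{ED}, and
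$a_z=1+w+O(v\wb)$.
\end{prop}

\begin{proof}
We have $e^u\partial_a^2\Gamma=-e^u(1+2w)a^{-3}\le-\frac14$. By Lemmas
\ref{lem:second} and \ref{lem:pointwise}(i), along a segment in $\mathcal A$,
\[
 \frac{d^2}{dt^2}\sum_in_i\lambda_i\le
 C\sum_{\abs\kappa\le KN^{1/3}}\abs\kappa\,p\,\norm{\dot a}^2
 \le\frac{C_Kv^2}G\norm{\dot a}^2 .
\]
Hence $\ddot\cI\le-\norm{\dot a}^2/(8G)$. The set $\mathcal A-1$ is closed,
bounded and convex in $L^2$, and $\cI(z,\cdot)$ is continuous on $\mathcal A$ by
Remark \ref{rem:cont}. Existence, uniqueness and \eqref{strong} follow.

By \eqref{first}, the gradient of $\cI$ with respect to $a$ is
\[
 \frac{e^u}{2G}\Bigl(\frac{1+2w}{a^2}-1-\cP\Bigr).
\]
The bracket is at most $-\wb+\abs\cP$ where $a=1+2\wb$, and at least
$2\wb-\abs\cP$ where $a=1-2\wb$. By Lemma \ref{lem:P} these quantities are
negative and positive, respectively. So at the maximizer the gradient vanishes
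almost everywhere. This is the last equation of \eqref{ED}. It can be written as
$a^2=(1+2w)/(1+\cP)$, and the expansion of $a_z$ follows.
\end{proof}

\section{Proof of Theorem \ref{thm:minmax}}

We minimize the reduced functional
\[
 \cF(z)=\max_{a\in\mathcal A}\cI(z,a),\qquad z\in\mathcal W\times\mathcal V .
\]
The set $\mathcal W$ is weakly compact in $L^2$. If $w_k\rightharpoonup w$ in
$\mathcal W$, then $u_k\to u$ uniformly, because $\wb/r$ is integrable. Since
$\Gamma$ is affine in $w$, Remark \ref{rem:cont} shows that each
$\cI(\cdot,a)$ is weakly continuous. Hence $\cF$ is weakly lower semicontinuous
and has a minimizer $z_*=(w,\nu)$. We write $a=a_{z_*}$. The functions $u$,
$\Phi_i$, $Q$, $\cE$ now refer to $(w,\nu,a)$.

The next lemma shows that a fixed fraction of the particles stays within radius
$L$. This is what produces the Coulomb tail.

\begin{lem}\label{lem:tight}
We have $\cF(z_*)\le N-GN^2/(64\ell_0)$ and $Q(L)\ge2\theta N$.
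\end{lem}

\begin{proof}
Let $w^0=GN/(8r)$ for $r\ge\ell_0$ and $w^0=0$ otherwise. Then
$w^0\in\mathcal W$. For this choice \eqref{tail}, with $\vartheta=1/8$, gives
$\lambda_i\le1-GN/(32\ell_0)$ on $I_{K_0}$, for every element of $\mathcal A$.
Also $e^u\Gamma\le(w^0)^2$. Therefore
\[
 \cF(w^0,\nu^0)\le N-\frac{GN^2}{32\ell_0}+\frac{GN^2}{64\ell_0},
\]
which proves the first claim.

At the minimizer, $\Gamma\ge-C_Kv^2\wb^2$ by Proposition \ref{prop:max}. So the
gravitational term in $\cI$ is at least $-C_Kv^4N$. On the other hand
$GN^2/\ell_0=v^2N/(8C_1K_0^2)$. Using Lemma \ref{lem:pointwise}(ii) and
\eqref{ubound}, we get for small $v$
\[
 \frac{GN^2}{128\ell_0}\le\sum_in_i(1-\lambda_i)
 \le8C_2\Bigl(p^2Q(L)+\frac{GN^2}L\Bigr).
\]
By the choice of $L$ this gives $Q(L)\ge Nr_0/L=2\theta N$.
\end{proof}

Let $z\in\mathcal W\times\mathcal V$ and $z_t=z_*+t(z-z_*)$ for $t\in(0,1]$. Put
$a_t=a_{z_t}$. By \eqref{strong},
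\[
 0\le\cF(z_t)-\cF(z_*)\le\cI(z_t,a_t)-\cI(z_*,a_t)-\frac1{16G}\norm{a_t-a}^2 .
\]
By \eqref{first}, the difference $\cI(z_t,a_t)-\cI(z_*,a_t)$ is $O(t)$. Thus
$a_t\to a$ in $L^2$ as $t\to0$. The mean value theorem and Remark
\ref{rem:cont} now give
\begin{equation}\label{vi}
 \partial_z\cI(z_*,a)[z-z_*]\ge0\qquad\text{for all }z\in\mathcal W\times\mathcal V .
\end{equation}

We first vary $w$. By \eqref{first} and Fubini's theorem,
\[
 \partial_w\cI[\dot w]=\frac1G\int Y\dot w\,\frac{dr}r,\qquad
 Y(r)=re^u\Bigl(1-\frac1a\Bigr)-\int_0^re^u\Bigl(\Gamma+\frac{a\cE}2\Bigr).
\]
We estimate the three terms of $Y$. By Proposition \ref{prop:max},
$e^u(1-1/a)=w+O(v\wb)$. Next,
$\int_0^r\abs\Gamma\le C\int_0^r\wb^2\le Cv^2r\wb(r)$. Finally,
$\frac12\int_0^re^ua\cE=(1+O(v^2))GQ(r)$ by \eqref{gap}. Together with
\eqref{Q}, this yields
\[
 Y(r)=rw(r)-GQ(r)+O\bigl(v\,r\wb(r)\bigr).
\]

Where $w=\wb$, we have $Y>0$ by \eqref{Q}. Where $w=\wl$, we have $Y<0$. This is
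clear for $r<L$. For $r\ge L$ it follows from Lemma \ref{lem:tight}, which gives
$Y\le(-\theta+O(v))GN$. But by \eqref{vi}, almost everywhere, $Y>0$ forces
$w=\wl$ and $Y<0$ forces $w=\wb$. Hence $Y=0$ almost everywhere.

In particular $b=1/a$ is locally absolutely continuous. Since
$\Gamma=w(1-b)-(1-b)^2/(2b)$, the equation $Y'=0$ reads
\[
 \frac{1-b^2}{2b}-rb'=\frac{\cE}{2b},\qquad\text{that is}\qquad
 \bigl(r(1-b^2)\bigr)'=\cE .
\]
With Proposition \ref{prop:max} and Remark \ref{rem:reg}, we have a solution of
\eqref{ED} with configuration $\nu$. Taking $\mathcal V=\{\nu\}$ and $K_0=K$
proves part (ii).

For part (i) we take $K_0=2$, and note that $I_2$ has room for $N$ particles. We
let $\mathcal V$ be the set of all configurations of $N$ particles supported in
$I_K$. By Lemma \ref{lem:levels}(i), $\lambda_i\ge1-Cv^2/K^2$ outside $I_K$. We
fix an absolute constant $K\ge2$ with $C/K^2<c_*$. By \eqref{bound}, every level
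outside $I_K$ is then above every level in $I_2$.

Fill the levels of $(u,a)$ in increasing order until $N$ particles are placed.
The result belongs to $\mathcal V$, and it minimizes $\sum n_i\lambda_i$ among
all families $\nu_i\in[0,1]$ with $N$ particles. By \eqref{vi}, $\nu$ minimizes
the same sum on $\mathcal V$, hence among all such families. So $\nu$ is filled
up to some $\mu\le1-c_*v^2$.

Finally, letting $r\to\infty$ in $Y(r)=0$ gives $M=\cF(z_*)$. The upper bound on
$M$ is in Lemma \ref{lem:tight}. The lower bound is
$M\ge\cI(z_*,1)\ge N(1-8p^2)$. \qed

\section{Proof of Theorem \ref{thm:OV}}

In this section $h=\sqrt G$, and we regard $u,a,\cE,\cP$ as functions of
$x=hr$. The next result concerns given metrics, which need not solve any
equation.

\begin{prop}\label{prop:weyl}
Consider $(A,1,1/h)$-admissible metrics with $a\ge1$, and configurations filled
up to $\mu\le1-\eps$. For small $h$ we have, with $C=C(A,\eps)$,
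\begin{equation}\label{EP}
 h^3N\le C,\qquad 0\le\cE\le Cx^{3/2}e^{-x},\qquad \abs\cP\le Cxe^{-x}.
\end{equation}
Suppose that, along a sequence $h\to0$, the metrics converge uniformly to a
continuous pair $(u_0,a_0)$ and $\mu\to\mu_0$. Put $\Omega_0=\mu_0e^{-u_0}$. Then
\[
 h^3N\to\int4\pi x^2\dens(\Omega_0)a_0\,dx,\qquad
 \cE\to8\pi x^2\rho(\Omega_0),\qquad \cP\to8\pi x^2P(\Omega_0),
\]
the last two limits being in the weak$^*$ topology of $L^\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:levels}(i), the occupied shells have $\abs\kappa,j\le C/h$.
Hence $h^3N\le C$. By Lemma \ref{lem:pointwise}(i) and \eqref{press},
\[
 \cE\le Ch^2\sum_{\abs\kappa\le C/h}\abs\kappa
 \Bigl(\frac r{\abs\kappa}\Bigr)^{3/2}\le Cx^{3/2},\qquad
 \abs\cP\le Ch^2\sum_{\abs\kappa\le C/h}r\le Cx .
\]
For $x\ge8A/\eps$, Lemma \ref{lem:pointwise}(iii) gives
$\cE+\abs\cP\le Ch^{-1}e^{-cx/h}$. This proves \eqref{EP}.

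For $0\le\lambda<1$, let $Z_\kappa(\lambda)$ be the Morse index of $q_\lambda$.
Up to a constant factor, this form is
\[
 \int\Bigl(\frac1{1+\Omega}\Bigl(\frac{hf'}a-\frac{h\kappa f}x\Bigr)^2
 +(1-\Omega)f^2\Bigr)a\,dx .
\]
Suppose $h\kappa\to k\ne0$. Up to a factor arbitrarily close to $1$, we may
replace $1/(1+\Omega)$ by a fixed smooth function which is constant near $0$ and
near $\infty$. After an integration by parts, the mixed term of the square is
then $O(h)\int f^2x^{-2}dx$. It is negligible compared with the term containing
$(h\kappa/x)^2$. What remains is a Sturm--Liouville form whose potential is
positive outside a compact subset of $(0,\infty)$. Dirichlet--Neumann bracketing
gives
\[
 hZ_\kappa(\lambda)\to\frac1\pi\int
 \Bigl(\lambda^2e^{-2u_0}-1-\frac{k^2}{x^2}\Bigr)_+^{1/2}a_0\,dx .
\]
By Lemma \ref{lem:levels}(i), $hZ_\kappa$ is bounded and vanishes for large
$\abs{h\kappa}$. Dominated convergence in $k$ yields
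\[
 h^3\sum_\kappa2\abs\kappa Z_\kappa(\lambda)\to
 \int4\pi x^2\dens(\lambda e^{-u_0})a_0\,dx .
\]
The limit is continuous in $\lambda$, so the claim on $N$ follows. Integrating
in $\lambda$ we also get
\begin{equation}\label{S}
 S_h:=h^3\sum_i2\abs\kappa(\mu-\lambda_i)_+\to
 S_0:=\int4\pi x^2e^{u_0}P(\Omega_0)a_0\,dx .
\end{equation}

Let $\phi\in C_c^\infty(0,\infty)$, and add $t\phi(x)$ either to $a$ or to
$e^{-u}$. For small $\abs t$, independent of $h$, the new metrics are
$(2A,1,1/h)$-admissible. The occupied levels remain less than $1$, since
$\abs{\dot\lambda_i}\le C\sup\abs\phi$. The limit \eqref{S} holds for the
perturbed quantities $S_h(t)$, $S_0(t)$, as its proof did not use $a\ge1$. We
keep the occupation numbers of $t=0$. By Lemmas \ref{lem:second} and
\ref{lem:pointwise}(i),
\[
 S_h(t)\ge h^3\sum_in_i(\mu-\lambda_i(t))\ge
 S_h(0)-t\,h^3\sum_in_i\dot\lambda_i(0)-C_\phi t^2 .
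\]
Let $h\to0$, and then $t\to0$ from both sides. We obtain
$-h^3\sum n_i\dot\lambda_i(0)\to\dot S_0(0)$. By \eqref{first}, in the two cases
this means
\begin{align*}
 \frac12\int\phi\,e^u\cP\,dx&\to\int4\pi x^2\phi\,e^{u_0}P(\Omega_0)\,dx,\\
 \frac12\int\phi\,ae^{2u}\cE\,dx&\to\int4\pi x^2\phi\,a_0e^{2u_0}\rho(\Omega_0)\,dx .
\end{align*}
Together with \eqref{EP}, this completes the proof.
\end{proof}

\subsection*{Proof of (iii)}
By \eqref{ED} and \eqref{EP}, the functions $u$ and $x(1-a^{-2})$ are uniformly
Lipschitz. With the assumed bounds, a subsequence of $(u,a)$ converges
uniformly, and we may suppose that $\mu$ converges. By Proposition
\ref{prop:weyl} the limit solves \eqref{OV} and has a positive number of
particles. Hence its central value is greater than $1$, and it is an OV star.

We note a consequence. For fixed $v\le c_0$ and $G\to0$, the stars of Theorem
\ref{thm:minmax}(i) satisfy the assumptions of (iii). Therefore
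\begin{equation}\label{small}
 \text{every number in }(0,c_0^{3/2}]\text{ is a value of }\cN(\omega).
\end{equation}

\subsection*{Proof of (i)}
By Theorem \ref{thm:minmax}(i), it suffices to find a Fermi star with
$h^3N=\cN_*$ for each $\cN_*\in[c_0^{3/2},\cN_0]$, under a smallness condition on
$h$ which does not depend on $\cN_*$. By \eqref{small} and the definition of
$\NOV$, there are $\omega_0,\omega_1>1$ with $\cN(\omega_0)<c_0^{3/2}$ and
$\cN(\omega_1)>\cN_0$. For $s\in\R$ let
\[
 \bar s=\min(1,\max(0,s)),\qquad \omega(s)=\omega_0+\bar s(\omega_1-\omega_0).
\]

\emph{Step 1: the classical map.} To a number $\omega$ and a pair of functions
$y=(\mathsf m,\mathsf q)$ we associate
\[
 a^{-2}=1-\frac{\mathsf m_+}x,\quad
 U=\mathsf q+\int_0^x\frac{a^2-1}{2t}dt,\quad u=U-U(\infty),\quad
 \mu=\omega e^{-U(\infty)},
\]
and
\[
 \Theta_0(\omega,y)=\Bigl(\int_0^x8\pi t^2\rho(\omega e^{-U})\,dt,\
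 \int_0^x4\pi t\,a^2P(\omega e^{-U})\,dt\Bigr).
\]
The OV star with central value $\omega$ corresponds to a fixed point $y_\omega$
of this Volterra map, and $y_\omega$ depends continuously on $\omega$. By
compactness there are $x_1\ge1$ and $\eps>0$ such that
$\omega e^{-U}\le1-2\eps$ on $[x_1,\infty)$ for all the stars with
$\omega=\omega(s)$.

For $\Lambda\ge1$, let $X$ be the Banach space of pairs of continuous functions
on $[0,\infty]$ with finite norm
\[
 \norm y_X=\sup_{x>0}e^{-\Lambda\min(x,x_1)}
 \Bigl(\frac{\abs{\mathsf m(x)}}{\min(x^2,1)}+\abs{\mathsf q(x)}\Bigr)
 +\sup_{x\ge x_1}x\abs{\mathsf q(x)-\mathsf q(\infty)} .
\]
Let $\omega=\omega(s)$ and $\norm{y-y_\omega}_X\le\delta$, with
$\delta e^{\Lambda x_1}$ small. Then the metric of $y$ is
$(A,1,1/h)$-admissible for a fixed $A$, and $a\ge1$. Moreover
$\omega e^{-U}\le1-\eps$ on $[x_1,\infty]$; in particular $\mu\le1-\eps$.

At each $x$, the values of $a$ and $U$ for $y$ and for $y_\omega$ differ by at
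most $Ce^{\Lambda\min(x,x_1)}\norm{y-y_\omega}_X$, with $C$ independent of
$\Lambda$. The functions $\rho$ and $P$ are locally Lipschitz, and the
integrands in $\Theta_0$ vanish beyond $x_1$. It follows that
$\norm{\Theta_0(\omega,y)-y_\omega}_X\le C\Lambda^{-1}\norm{y-y_\omega}_X$. We
fix $\Lambda$ so large that
\begin{equation}\label{contr}
 \norm{\Theta_0(\omega,y)-y_\omega}_X\le\delta/2 .
\end{equation}
We then take $\delta$ so small that $\int4\pi x^2\dens(\omega e^{-U})a\,dx$
stays below $c_0^{3/2}$ for $\omega=\omega_0$, and above $\cN_0$ for
$\omega=\omega_1$, with a fixed margin.

\emph{Step 2: the quantum map.} For $(\omega,y)$ as above, the configurations
$\nu$ filled up to $\mu$ form a nonempty compact convex set. For such $\nu$ put
\[
 \Theta_h(\omega,y,\nu)=\Bigl(\int_0^x\cE\,dt,\ \int_0^x\frac{a^2\cP}{2t}\,dt\Bigr).
\]
By \eqref{EP}, for a suitable $C$ and small $h$, all the values of $\Theta_h$ and
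of $\Theta_0$ belong to
\[
 \mathcal C=\{y:\ y(0)=0,\ \abs{\mathsf m'}\le Cx^{3/2}e^{-x},\
 \abs{\mathsf q'}\le Ce^{-x}\}.
\]
This set is convex, and it is compact in $X$ by the Arzel\`a--Ascoli theorem. Let
\[
 \mathcal K=\{(s,\xi):\ \abs s\le B,\ \xi\in\mathcal C-\mathcal C,\
 \norm\xi_X\le\delta\}.
\]
For $(s,\xi)\in\mathcal K$ we write $\omega=\omega(s)$ and $y=y_\omega+\xi$.
Since $\mathcal K$ is compact, Proposition \ref{prop:weyl} shows that, as
$h\to0$,
\begin{equation}\label{unif}
 \norm{\Theta_h(\omega,y,\nu)-\Theta_0(\omega,y)}_X\to0,\qquad
 h^3N-\int4\pi x^2\dens(\omega e^{-U})a\,dx\to0,
\end{equation}
uniformly with respect to $(s,\xi)$ and $\nu$.

\emph{Step 3: the fixed point.} To $(s,\xi)\in\mathcal K$ we assign the set of
all points
\[
 \bigl(\bar s+\cN_*-h^3N,\ \Theta_h(\omega,y,\nu)-y_\omega\bigr),
 \qquad\nu\text{ filled up to }\mu .
\]
This set is convex, because the expression is affine in $\nu$. It is contained
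in $\mathcal K$ if $B$ is large and $h$ is small, by \eqref{EP}, \eqref{contr}
and \eqref{unif}. For fixed $h$ the map has closed graph, by Remark
\ref{rem:cont}. A map from a compact convex subset of a Banach space into its
nonempty convex subsets has a fixed point if its graph is closed \cite{Fan}.

At a fixed point, $y=\Theta_h(\omega,y,\nu)$ for some $\nu$ filled up to $\mu$.
Thus $\mathsf m=\int_0^x\cE\ge0$ and $2xu'=a^2(1+\cP)-1$. These are the
equations \eqref{ED}, and by Remark \ref{rem:reg} we have a Fermi star.

Furthermore $s-\bar s=\cN_*-h^3N$. If $s>1$, then $\omega=\omega_1$ and
$h^3N<\cN_*\le\cN_0$. This contradicts \eqref{unif} and the choice of $\delta$.
The case $s<0$ is excluded in the same way. Hence $s=\bar s$ and $h^3N=\cN_*$.

\subsection*{Proof of (ii)}
Fix $\omega>1$, and repeat the three steps with $\omega_0=\omega_1=\omega$,
omitting the variable $s$ and the conditions on the number of particles. For
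every small $\delta$, and all $h$ small in terms of $\delta$, we obtain a Fermi
star with $\norm{y-y_\omega}_X\le\delta$. It remains to let $\delta\to0$ and to
use \eqref{unif}. \qed

\begin{thebibliography}{99}

\bibitem{CZN}
V.~Coti~Zelati and M.~Nolasco.
\newblock Ground state for the relativistic one electron atom.
\newblock arXiv preprint, October 2018.

\bibitem{DES}
J.~Dolbeault, M.~J. Esteban, and E.~S\'er\'e.
\newblock On the eigenvalues of operators with gaps. Application to Dirac
operators.
\newblock {\em J. Funct. Anal.}, 174:208--226, 2000.

\bibitem{ELS}
M.~J. Esteban, M.~Lewin, and E.~S\'er\'e.
\newblock Variational methods in relativistic quantum mechanics.
\newblock {\em Bull. Amer. Math. Soc.}, 45:535--593, 2008.

\bibitem{Fan}
K.~Fan.
\newblock Fixed-point and minimax theorems in locally convex topological linear
spaces.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 38:121--126, 1952.

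\bibitem{FSY1}
F.~Finster, J.~Smoller, and S.-T. Yau.
\newblock Particlelike solutions of the Einstein--Dirac equations.
\newblock {\em Phys. Rev. D}, 59:104020, 1999.

\bibitem{FSY2}
F.~Finster, J.~Smoller, and S.-T. Yau.
\newblock Non-existence of black hole solutions for a spherically symmetric,
static Einstein--Dirac--Maxwell system.
\newblock {\em Comm. Math. Phys.}, 205:249--262, 1999.

\bibitem{LHHD}
P.~E.~D. Leith, C.~A. Hooley, K.~Horne, and D.~G. Dritschel.
\newblock Fermion self-trapping in the optical geometry of Einstein--Dirac
solitons.
\newblock {\em Phys. Rev. D}, 101:106012, 2020.

\bibitem{LL}
E.~Lenzmann and M.~Lewin.
\newblock Minimizers for the Hartree--Fock--Bogoliubov theory of neutron stars
and white dwarfs.
\newblock {\em Duke Math. J.}, 152:257--315, 2010.

\bibitem{LS}
E.~H. Lieb and B.~Simon.
\newblock The Thomas--Fermi theory of atoms, molecules and solids.
\newblock {\em Adv. Math.}, 23:22--116, 1977.

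\bibitem{LY}
E.~H. Lieb and H.-T. Yau.
\newblock The Chandrasekhar theory of stellar collapse as the limit of quantum
mechanics.
\newblock {\em Comm. Math. Phys.}, 112:147--174, 1987.

\bibitem{OV}
J.~R. Oppenheimer and G.~M. Volkoff.
\newblock On massive neutron cores.
\newblock {\em Phys. Rev.}, 55:374--381, 1939.

\bibitem{RR}
T.~Ramming and G.~Rein.
\newblock Spherically symmetric equilibria for self-gravitating kinetic or fluid
models in the nonrelativistic and relativistic case: a simple proof for finite
extension.
\newblock {\em SIAM J. Math. Anal.}, 45:900--914, 2013.

\bibitem{RN}
S.~Rota~Nodari.
\newblock Perturbation method for particle-like solutions of the
Einstein--Dirac equations.
\newblock {\em Ann. Henri Poincar\'e}, 10:1377--1393, 2010.

\bibitem{RB}
R.~Ruffini and S.~Bonazzola.
\newblock Systems of self-gravitating particles in general relativity and the
concept of an equation of state.
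\newblock {\em Phys. Rev.}, 187:1767--1783, 1969.

\bibitem{Sere}
E.~S\'er\'e.
\newblock A new definition of the Dirac--Fock ground state.
\newblock arXiv:2211.10196.

\bibitem{St}
D.~Stuart.
\newblock Existence and Newtonian limit of nonlinear bound states in the
Einstein--Dirac system.
\newblock {\em J. Math. Phys.}, 51:032501, 2010.

\bibitem{Th}
B.~Thaller.
\newblock {\em The Dirac equation}.
\newblock Springer-Verlag, Berlin, 1992.

\end{thebibliography}
\end{document}
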